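\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GAC}{\mathrm{GAC}}
\newcommand{\op}{\mathrm{op}}

\title{Worst-Case Hardness of Optimal Robust Mean Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
When an adversary replaces a fraction $\eps$ of a $p$-dimensional Gaussian sample, the mean can be estimated with an error of order $\eps$. The standard polynomial-time estimators only guarantee $\eps\sqrt{\log(1/\eps)}$. We derive this gap from the randomized Exponential Time Hypothesis, a worst-case assumption about 3-SAT. The inliers in our model have Gaussian coordinates of unit variance, any $p^\gamma$ of which are independent, for some $\gamma>0$. Both rates above remain attainable in this model. We prove that every polynomial-time estimator, with any polynomial number of observations, has an error of at least $\eps\sqrt{\log(1/\eps)}$ divided by a power of $\log\log(1/\eps)$. An error of order $\eps$ requires time $p^{\log^{\Omega(1)}(1/\eps)}$. Finally, we extend the lower bound to halfspace neighborhoods of a Gaussian law, and prove its analogue, with rate $\eps\log(1/\eps)$, for covariance matrices.
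\end{abstract}

\section{Introduction}

A central aim of robust statistics is an estimator of the mean that is both computationally tractable and statistically optimal. For $n$ observations from $\cN_p(\mu,I)$, of which $\eps n$ are altered by an adversary, the optimal error is of order $\sqrt{p/n}+\eps$. It is reached by Tukey's median \cite{CGR}, which is hard to compute. Tractable methods, starting with \cite{DKK16}, pay an extra factor $\sqrt{\log(1/\eps)}$ in the second term. The iteratively reweighted mean of Dalalyan and Minasyan \cite{DM} is a good example. It is tractable, equivariant and asymptotically efficient, and it has a high breakdown point, but it misses the minimax rate by this factor.

The factor is believed to be unavoidable, mainly because statistical query algorithms cannot remove it \cite{DKS}. That is a statement about one family of algorithms. Hopkins and Li \cite{HL} asked whether the known error rates are optimal among all polynomial-time algorithms, and began the search for answers based on worst-case complexity. The obstacle is that a reduction must turn an arbitrary combinatorial instance into data whose inliers are regular in every direction, without knowing their mean.

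This paper gives such a reduction. The inliers it produces have exactly Gaussian coordinates, and any $p^\gamma$ of these are independent. In particular, all their moments of degree at most $p^\gamma$ are those of $\cN_p(\mu,I)$. For this model we show that:
\begin{itemize}
\item the rate $\sqrt{p/n}+\eps$ is attainable, and the iteratively reweighted mean attains $\eps\sqrt{\log(1/\eps)}$ with a polynomial sample size;
\item under the Exponential Time Hypothesis, every tractable estimator has an error of at least $\eps\log^{1/2-o(1)}(1/\eps)$, so that the iteratively reweighted mean is nearly optimal among them;
\item under the same hypothesis, an error $O(\eps)$ cannot be reached in time $O(p^K)$ with $K\le\log^{1/13}(1/\eps)$, however the implied constant depends on $\eps$.
\end{itemize}
The lower bounds do not cover estimators whose guarantee requires all $p$ coordinates to be jointly independent. We return to this point in Section~\ref{s:prior}.

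Section~\ref{s:model} sets up the model and Section~\ref{s:approach} outlines the reduction. Earlier work is discussed in Section~\ref{s:prior}. The building blocks and the main theorem are in Section~\ref{s:formal}, two extensions are in Section~\ref{s:ext}, and the remaining proofs are in Section~\ref{s:proofs}.

We write $[k]=\{1,\dots,k\}$, $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_\op$ and $\|\cdot\|_{\rm F}$ for the operator and Frobenius norms. The letter $C$ denotes universal constants.

\section{Contamination model and tractable estimators}\label{s:model}

\begin{definition}
A law on $\RR^p$ is \emph{$D$-wise Gaussian} with parameters $(\mu,\Sigma)$ if any $D$ of its coordinates have the same joint distribution as under $\cN_p(\mu,\Sigma)$. The law $\bP_n$ of $X_1,\dots,X_n$ belongs to $\GAC_D(\mu,\Sigma,\eps)$ if there are i.i.d.\ vectors $Y_1,\dots,Y_n$ with such a law for which $|\{i:X_i\ne Y_i\}|\le\eps n$.
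\end{definition}

For $D=p$ this is the Gaussian model with adversarial contamination of \cite{DM}.

\begin{definition}
Fix $\eps$. An \emph{estimator of exponent $K$} is a randomized Turing machine that, given $p$, chooses a sample size $n=n(p)$, reads binary digits of the observations and returns an estimate. Both $n$ and the number of steps are $O(p^K)$. The machine and the implied constant may depend on $\eps$ arbitrarily.
\end{definition}

An estimator whose running time and sample size are polynomial in $p$ and $1/\eps$ thus has an exponent that does not depend on $\eps$. We call it tractable.

\begin{definition}
The randomized \emph{Exponential Time Hypothesis} (ETH) states that, for some $\lambda_0>0$, no bounded-error algorithm decides 3-SAT on $N$ variables in time $O(2^{\lambda_0N})$.
\end{definition}

Call a 3-CNF formula \emph{simple} if it has exactly one satisfying assignment and each variable occurs at most three times. We use ETH in the following form.
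\begin{quote}
(H) For some $\lambda_0>0$, no algorithm running in time $O(2^{\lambda_0N})$ finds, with probability at least $1/2$, the satisfying assignment of every simple formula on $N$ variables.
\end{quote}
This follows from two published results. If 3-SAT with at most one solution can be decided in randomized time $O(2^{\lambda N})$ for every $\lambda>0$, then ETH fails \cite{CIKP}. For every $\lambda>0$, a 3-CNF formula can be rewritten, in time $2^{\lambda N}N^{O(1)}$, as a disjunction of at most $2^{\lambda N}$ such formulas on the same variables with $O_\lambda(N)$ clauses each \cite{IPZ}. Giving each occurrence its own variable, and linking the copies by a cycle of implications, then makes a uniquely satisfiable formula simple.

The usual rates survive in the enlarged model. In the next two facts, proved in Section~\ref{s:upper}, we assume that $\eps\le0.1$, $D\ge4\log(1/\eps)$ and $\bP_n\in\GAC_D(\mu,I,\eps)$.

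\begin{fact}\label{f:minimax}
Some estimator satisfies $\bE[\|\hat\mu-\mu\|\wedge1]\le C(\sqrt{p/n}+\eps)$.
\end{fact}

\begin{fact}\label{f:IR}
If $n\ge p^2/\eps^2$, the iteratively reweighted mean satisfies $\bE\|\hat\mu^{\rm IR}-\mu\|\le C\eps\sqrt{\log(1/\eps)}$.
\end{fact}

\section{Hiding a satisfying assignment in the mean}\label{s:approach}

Our main result, stated precisely as Theorem~\ref{t:main}, nearly matches Fact~\ref{f:IR}.

\begin{fact}\label{f:hard}
Under ETH, the worst-case error of every tractable estimator over $\GAC_D(\mu,I,\eps)$ is at least $\eps\log^{1/2-o(1)}(1/\eps)$ as $\eps\to0$, even when $D$ is a small power of $p$.
\end{fact}

We split the coordinates into $k\approx\log(1/\eps)$ blocks. The mean is supported on a hidden set $S=\{S_1,\dots,S_k\}$ with one element per block. The observed law looks standard Gaussian on any $p^\gamma$ coordinates, with one exception: for each $T\subset[k]$ of size larger than a threshold $m$, the product of the signs of the coordinates $S_j$, $j\in T$, is slightly biased. With suitable biases, the law of the coordinates in $S$ is within total variation $\eps/2$ of a Gaussian whose mean has norm about $\eps\sqrt k/m$. The task is therefore to create these biases without knowing $S$, and with $m$ much smaller than $\sqrt k$.

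To do so, we encode the solution of a simple formula by a bivariate polynomial over a finite field. Each block is responsible for a few rows and columns of its table of values. A coordinate of the block, called a \emph{label}, is a guess for these rows and columns, and $S_j$ is the correct guess. Any two blocks overlap where the rows of one meet the columns of the other. We attach a random sign to each possible content of each overlap, and give a label the product of the signs of its overlaps with the other blocks of $T$. In the product over the correct labels each sign appears twice, which creates the bias.

The main difficulty is to prevent such a cancellation for every other set of at most $p^\gamma$ labels. We proceed in two stages. First, labels also specify derivatives of the polynomial. An argument based on differential equations then rules out cancellations in sets of up to $W$ labels, where $W>k$ although $m$ is only a power of $\log k$. Second, this forces larger cancelling sets to be very redundant, and hence few. Deleting labels at random destroys all of them, while $S$ survives with probability about $1/p$.

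\section{Relation to prior work and discussion}\label{s:prior}

The closest result is that of Diakonikolas, Kane and Stewart \cite{DKS}. They showed that statistical query algorithms need superpolynomial resources to improve on $\eps\sqrt{\log(1/\eps)}$ for the mean, or on $\eps\log(1/\eps)$ for the covariance. For the mean, they also reached error $O(\eps)$ in time $p^{O(\sqrt{\log(1/\eps)})}$. We borrow their idea of hiding a nearly Gaussian law whose low-order moments vanish. Sum-of-squares lower bounds for such instances are proved in \cite{DKPP}. These results concern exactly Gaussian inliers but restricted algorithms. Restricted models can give wrong predictions, as the low-degree method does for robust subspace recovery \cite{JV}.

Some particular robust estimators are NP-hard to compute \cite{Ber}, which does not exclude other estimators with the same accuracy. Brennan and Bresler \cite{BB} obtained hardness of robust \emph{sparse} mean estimation from an average-case variant of the planted clique conjecture. Hopkins and Li \cite{HL} proved, under the small-set expansion hypothesis, that moment bounds and resilience are hard to certify. For estimation itself they needed a nonstandard variant of that hypothesis, and their inliers are only resilient. We know of no earlier computational lower bound on the error rate of Euclidean robust mean estimation that rests on a standard worst-case hypothesis.

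Several tools come from elsewhere. Sparse parities were embedded in Gaussian space in \cite{KK}. Our encoding combines the vector-valued codes of \cite{GLRSW}, the row and column test of \cite{PS}, and division by a vanishing polynomial as in \cite{BS}. Dispersers were used for parameterized gap problems in \cite{CCK}. Lemmas~\ref{l:ode} and~\ref{l:tangent} adapt the separant method of Kopparty \cite{Kop} and of Kalev and Ta-Shma \cite{KT}; see also \cite{ESZ}. Lifting a row to a bivariate function, in Lemma~\ref{l:lines}, is in the spirit of \cite{AS}. The passage from unique neighbors to limited independence goes back to \cite{Sie}.

Three limitations should be kept in mind. Our inliers are not fully independent, and we do not obtain hardness from ETH for $D=p$. The bound is asymptotic: it needs a very small $\eps$, and we have not tried to reduce the power of $\log\log(1/\eps)$. Finally, the adversary must be able to remove observations. For Gaussian data under Huber's contamination, error $O(\eps)$ is tractable \cite{DKK18}.

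\section{Formal statement of the main building blocks}\label{s:formal}

From now on $\eps$ is smaller than a universal constant, and
\[
b=\lfloor\log_2\log_2(1/\eps)\rfloor,\qquad k=2^b,\qquad 1\le K\le\log^{1/12}(1/\eps),
\]
with $K$ an integer. These quantities stay fixed while the formula grows. In running times, multiplicative constants may depend on them, but the constants hidden in exponents are universal.

The first building block creates the hidden parities.

\begin{proposition}\label{p:parity}
There are an integer $m\le CK^6b^{31}$, a number $\gamma>0$ and a randomized procedure with the following properties. Given a simple formula on $N$ variables, $N$ large, it builds in time $d^{O(1)}$ a set of $p=kd$ coordinates, split into $k$ blocks of size $d$. Here $d=d(N)\to\infty$ and $d\le2^{CN/(Kb)}$. With probability at least $1/(2d)$, there is a set $S=\{S_1,\dots,S_k\}$, with $S_j$ in block $j$, such that:
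\begin{enumerate}
\item[(a)] Given $T\subset[k]$ with $|T|\ge m$ and $\sigma\in\{\pm1\}$, one can draw in time $d^{O(1)}$ a vector $\xi\in\{\pm1\}^p$ such that, for every nonempty set $Z$ of coordinates with $|Z\setminus S|\le p^\gamma$,
\[
\bE\prod_{z\in Z}\xi_z=\begin{cases}\sigma&\text{if }Z=\{S_j:j\in T\},\\0&\text{otherwise.}\end{cases}
\]
\item[(b)] Given one coordinate in each block, at least half of them in $S$, one can compute the satisfying assignment in time $d^{O(1)}$.
\end{enumerate}
\end{proposition}

The second shows that parities of order larger than $m$ can imitate a shift of the mean. Let
\[
\psi(x)=\frac{x}{2\sqrt b}\,\mathbf 1(|x|\le2\sqrt b).
\]

\begin{proposition}\label{p:density}
There are coefficients $(a_T)_{T\subset[k],\,|T|>m}$ with $\sum_T|a_T|\le1/3$, and a number $\lambda\ge\eps/(12m\sqrt b)$, such that the law with density
\begin{equation}\label{e:g}
g(x)=1+\sum_{|T|>m}a_T\prod_{j\in T}\psi(x_j)
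\end{equation}
with respect to $\cN_k(0,I)$ is within total variation $\eps/2$ of $\cN_k((\lambda,\dots,\lambda),I)$.
\end{proposition}

Together they give the precise form of Fact~\ref{f:hard}.

\begin{theorem}\label{t:main}
Assume ETH. There is $\eps_0>0$ such that, for every $\eps\le\eps_0$ and every integer $1\le K\le\log^{1/12}(1/\eps)$, the following holds with some $\gamma>0$ and $D=\lfloor p^\gamma\rfloor$. For every estimator $\hat\mu$ of exponent $K$, and for infinitely many $p$, there are $\mu\in\RR^p$ and $\bP_n\in\GAC_D(\mu,I,\eps)$ such that
\[
\bP_n\bigg(\|\hat\mu-\mu\|>\frac{\eps\sqrt{\log(1/\eps)}}{K^6\,(\log\log(1/\eps))^{32}}\bigg)>\frac13 .
\]
\end{theorem}

\begin{proof}
Take $\gamma$ from Proposition~\ref{p:parity} and suppose that $\hat\mu$ violates the claim. By the bounds on $m$ and $\lambda$, the threshold in the display is at most $\lambda\sqrt k/2$ for small $\eps$. So, for all large $p$ and every law in the model,
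\begin{equation}\label{e:good}
\|\hat\mu-\mu\|\le\lambda\sqrt k/2\quad\text{with probability at least }2/3.
\end{equation}
Run the procedure of Proposition~\ref{p:parity} on a simple formula, and condition on an outcome for which (a) and (b) hold.

\emph{The observations.} With probability $|a_T|$, draw $\xi$ as in (a) with this $T$ and $\sigma=\operatorname{sign}(a_T)$. With the remaining probability, draw $\xi$ uniformly. Given $\xi$, draw the coordinates $X_z$ independently, with density $1+\xi_z\psi$ with respect to $\cN(0,1)$. Let $F$ be the law of $X$. Let $J$ be a set of at most $D$ coordinates outside $S$. By (a), the density of $X_{S\cup J}$ with respect to the standard Gaussian law is
\begin{equation}\label{e:marg}
\bE\prod_{z\in S\cup J}\big(1+\xi_z\psi(x_z)\big)=g(x_S).
\end{equation}

\emph{The inliers.} Let $g^*$ be the density of $\cN_k((\lambda,\dots,\lambda),I)$ with respect to $\cN_k(0,I)$. Since $g\ge2/3$, we can define a law $F^*$ by $dF^*/dF=g^*(x_S)/g(x_S)$. By \eqref{e:marg}, the density of $X_{S\cup J}$ under $F^*$ is $g^*(x_S)$. Hence $F^*$ is $D$-wise Gaussian with parameters $(\mu,I)$, where $\mu=\lambda\mathbf 1_S$. The total variation distance between $F$ and $F^*$ equals that between their marginals on $S$, so it is at most $\eps/2$.

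Take i.i.d.\ pairs $(X_i,Y_i)$ with $X_i\sim F$, $Y_i\sim F^*$ and $\bP(X_i\neq Y_i)\le\eps/2$. By Markov's inequality, with probability at least $1/2$ the two samples differ in at most $\eps n$ places. The sample equal to $(X_i)$ on this event, and to $(Y_i)$ otherwise, has a law in $\GAC_D(\mu,I,\eps)$. By \eqref{e:good}, the estimator applied to $(X_i)$ has error at most $\lambda\sqrt k/2$ with probability at least $2/3-1/2=1/6$.

\emph{Decoding.} In each block, select a coordinate where $\hat\mu$ is largest. A block in which this is not $S_j$ contributes at least $\lambda^2/2$ to $\|\hat\mu-\mu\|^2$. So at most $k/2$ selections are wrong, and (b) gives the satisfying assignment.

\emph{Running time.} The estimator reads $O(p^K)$ digits. The data can be generated to that many digits, with total variation error at most $1/100$, in time $d^{O(K)}$. One trial thus succeeds with probability at least $1/(20d)$, and its output can be checked. With $20d$ trials, we solve the formula with probability at least $1/2$ in time $d^{O(K)}=2^{O(N/b)}$. This contradicts (H) when $b$ is large enough, that is, when $\eps$ is small enough.
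\end{proof}

For $K=\lfloor\log^{1/13}(1/\eps)\rfloor$, the lower bound is $\eps\log^{1/26-o(1)}(1/\eps)$. This gives the third claim of the introduction.

\section{Halfspace neighborhoods and covariance matrices}\label{s:ext}

\subsection{Laws close to a Gaussian on all halfspaces}

Following \cite{DL}, one may keep an exactly Gaussian reference law and measure contamination on halfspaces. The observations are then i.i.d.\ from a law $F$ such that
\begin{equation}\label{e:half}
|F(A)-\cN_p(\mu,I)(A)|\le\eps\quad\text{for every halfspace }A.
\end{equation}
In this model the minimum distance estimator has error $O(\eps)$ once $n\ge p/\eps^2$, by the Vapnik--Chervonenkis inequality.

\begin{theorem}
Theorem~\ref{t:main} holds with $\GAC_D(\mu,I,\eps)$ replaced by the set of laws $F^{\otimes n}$ satisfying \eqref{e:half}.
\end{theorem}

\begin{proof}
Consider $F$ and $F^*$ from the proof of Theorem~\ref{t:main}. For a unit vector $u$ and $Y\sim F^*$, the first $D$ moments of $u^\top(Y-\mu)$ are standard Gaussian. By the method of moments, the Kolmogorov distance to $\cN(0,1)$ tends to zero as $D\to\infty$, uniformly over laws with this property. For large $p$ it is at most $\eps/2$, so $F$ satisfies \eqref{e:half}. The rest of the proof is unchanged.
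\end{proof}

\subsection{Estimation of the covariance matrix}

Proposition~\ref{p:parity} can hide any density of the form \eqref{e:g}. Another choice of coefficients gives the following result.

\begin{theorem}\label{t:cov}
In the setting of Theorem~\ref{t:main}, for every estimator $\hat\Sigma$ of exponent $K$ and for infinitely many $p$, there are a matrix $\Sigma$ with $I/2\preceq\Sigma\preceq2I$ and a law $\bP_n\in\GAC_D(0,\Sigma,\eps)$ such that
\[
\bP_n\bigg(\|\hat\Sigma-\Sigma\|_\op>\frac{\eps\log(1/\eps)}{K^{12}\,(\log\log(1/\eps))^{64}}\bigg)>\frac13 .
\]
\end{theorem}

For comparison, the optimal rate for Gaussian data is $\eps$ \cite{CGR}, and the polynomial-time estimator of \cite{DKK16} has rate $\eps\log(1/\eps)$.

\section{Postponed proofs}\label{s:proofs}

Sections~\ref{s:par} to~\ref{s:prop1} prove Proposition~\ref{p:parity}. The later sections are independent of them.

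\subsection{Parameters and blocks}\label{s:par}

Set
\begin{gather*}
s=2b,\quad h=Kb^4,\quad\Delta=3h,\quad E=2s\Delta^2,\quad\tau=s(s+1)E,\quad\kappa=15\Delta\tau,\\
Q=2\kappa,\quad m=Q(2bQ+1),\quad W=4bQk,\quad\gamma=\frac1{8kb(\Delta+1)}.
\end{gather*}
Then $\tau\le CK^2b^{11}$, $Q\le CK^3b^{15}$ and $m\le CK^6b^{31}$. Since $K\le(2k)^{1/12}$ and $2^s=k^2$, for large $b$ we have
\begin{equation}\label{e:par}
2Q\le k,\qquad 2bW(\tau+1)<2^s .
\end{equation}
Fix a prime $q\in(Q,2Q]$ and view $[Q]$ as a subset of $\FF=\FF_q$. Let $L=\lceil4N/h^2\rceil$. We identify the vector space $\FF^{3L}$ with the field $\KK$ of $q^{3L}$ elements. The multiplication of $\KK$ is used only in the analysis. Finally, let
\[
d=|\KK|^{2b(s+1)(\Delta+1)},\qquad p=kd.
\]
Since $\log_2q\le b$, we have $\log_2d\le Cb^3N/h=CN/(Kb)$ for large $N$.

\begin{lemma}\label{l:disp}
There are nonempty sets $B_1,\dots,B_k\subset[Q]$, each of size at most $b$, such that every $A\subset[Q]$ with $|A|\le\kappa$ contains $B_j$ for fewer than $Q$ indices $j$.
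\end{lemma}

\begin{proof}
Form each $B_j$ from $b$ independent uniform points. For a fixed $A$ we have $\bP(B_j\subset A)\le2^{-b}=1/k$. The probability of failure is thus at most $2^Q\binom kQk^{-Q}\le2^Q/Q!<1$.
\end{proof}

We fix such sets. Any $Q$ of them cover more than $\kappa\ge\Delta$ points.

\subsection{Encoding the formula by a polynomial}

Assign each clause to one of $h$ rows and each variable to one of $h$ columns, independently and uniformly. An occurrence of a variable in a clause then falls in a uniform cell of an $h\times h$ grid. There are at most $3N$ occurrences, and two of them have independent cells unless they share a clause or a variable. By Chebyshev's inequality, with probability $1-o(1)$ every cell receives at most $L$ occurrences. We assume from now on that this is the case.

Give each cell $L$ slots with values in $\FF$, and give each occurrence its own slot. In row $i$, each clause yields one equation: a product of at most three affine functions of its slots must vanish. In column $j$, each slot yields one equation: an unused slot equals $0$, the first occurrence of a variable satisfies $u^2=u$, and any later occurrence equals the first. After padding with trivial equations, we obtain polynomial maps
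\[
\mathsf R_i,\ \mathsf C_j:(\FF^L)^h\to(\FF^L)^h
\]
of degree at most $3$. Exactly one filling of the grid makes each $\mathsf R_i$ vanish on row $i$ and each $\mathsf C_j$ vanish on column $j$. It records the satisfying assignment.

Let $\Lambda_1,\dots,\Lambda_h$ be the Lagrange polynomials of the nodes $1,\dots,h$, and let $V(x)=\prod_{i\le h}(x-i)$. Write a polynomial over $\KK$ as $f=(f^0,f^1,f^2)$, each component having coefficients in $\FF^L$. Say that $f\in\KK[y]$ \emph{passes the row test at} $\alpha\in\FF$ if $\deg f^0<h$ and
\begin{equation}\label{e:test}
\sum_{i,j\le h}\Lambda_i(\alpha)\Lambda_j(y)\,\mathsf R_i\big(f^0(1),\dots,f^0(h)\big)_j=V(\alpha)f^1(y).
\end{equation}
The \emph{column test} is the same with $\mathsf C$ and $f^2$ in place of $\mathsf R$ and $f^1$.

\begin{lemma}\label{l:code}
There is $P^*\in\KK[x,y]$, of degree at most $\Delta$ in each variable, such that every $P^*(\alpha,\cdot)$ passes the row test at $\alpha$ and every $P^*(\cdot,\beta)$ passes the column test at $\beta$. Its values on $[h]^2$ give the satisfying assignment. Any $P$ with these degree bounds that passes more than $2\Delta$ row tests and more than $2\Delta$ column tests equals $P^*$.
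\end{lemma}

\begin{proof}
Let the component $P^{*0}$ interpolate the solution, with degree less than $h$ in each variable. With $\alpha=x$ and $f^0=P^{*0}(x,\cdot)$, the left side of \eqref{e:test} has degree less than $4h$ in $x$ and less than $h$ in $y$. It vanishes for $x\in[h]$. Define $P^{*1}$ as its quotient by $V(x)$, and define $P^{*2}$ symmetrically.

Now consider $P$. For $i\ge h$, the coefficient of $y^i$ in $P^0$ vanishes at more than $\Delta$ values of $x$, so it is zero. By symmetry, $P^0$ has degree less than $h$ in each variable. Both sides of \eqref{e:test} then have degree at most $4h<2\Delta$ in $\alpha$, so \eqref{e:test} holds identically. The same is true for columns. Evaluating on $[h]$ shows that $P^0$ solves the grid equations. Hence $P^0=P^{*0}$, and the two identities determine $P^1$ and $P^2$.
\end{proof}

\subsection{Tangencies of rational functions}

Let $\LL$ be a field of characteristic $q$, and let $G\in\LL[Y_0,\dots,Y_s]$ be nonconstant of degree at most $s$. If $Y_r$ is the last variable occurring in $G$, the \emph{separant} of $G$ is $H=\partial G/\partial Y_r$. It has smaller degree than $G$, and it is nonzero because $s<q$. For an element $f$ of a commutative $\LL$-algebra with an $\LL$-linear derivation, write $G[f]=G(f,f',\dots,f^{(s)})$.

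\begin{lemma}\label{l:ode}
There are polynomials $U_i$ depending only on $G$, with $\deg U_i\le1+2i(s-1)$, such that $f^{(i)}=U_i[f]/H[f]^{2i}$ for all $i\ge0$ whenever $G[f]=0$ and $H[f]$ is invertible.
\end{lemma}

\begin{proof}
For $U\in\LL[Y_0,\dots,Y_r]$, put $\mathcal DU=\sum_{e<r}Y_{e+1}(H\,\partial_eU-\partial_eG\,\partial_rU)$. This operator raises degrees by at most $s-1$. Differentiating $G[f]=0$ and eliminating $f^{(r+1)}$ gives $H[f]\,(U[f])'=(\mathcal DU)[f]$. The claim follows by induction, with $U_0=Y_0$ and $U_{i+1}=H\,\mathcal DU_i-2i\,U_i\,\mathcal DH$.
\end{proof}

A function in $\LL(y)$ has \emph{height} at most $E$ if it is a ratio of polynomials of degree at most $E$. Two functions are \emph{tangent} at $\beta$ if both are regular there and their derivatives of orders $0,\dots,s$ agree there.

\begin{lemma}\label{l:tangent}
Any set of at most $2bW$ functions in $\LL(y)$ of height at most $E$ can be ordered so that, for each function, there are at most $\tau$ points where it is tangent to some later one.
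\end{lemma}

\begin{proof}
Let $f=u/v$ in lowest terms have height at most $E$. For $e\le s$, the function $v^{s+1}f^{(e)}$ is a polynomial of degree at most $(s+1)E$. So if $\deg G\le s$, then $v^{s(s+1)}G[f]$ is a polynomial of degree at most $\tau$. The equation $G[f]=0$ therefore imposes at most $\tau+1$ linear conditions on $G$, which has $\binom{2s+1}s\ge2^s$ coefficients. By \eqref{e:par}, some nonzero $G$ vanishes on the whole set. Take one of least degree.

Its separant satisfies $H[f]\ne0$ for some $f$ in the set. Then $H[f]$ vanishes at no more than $\tau$ points where $f$ is regular. Suppose that a member $\tilde f$ of the set is tangent to $f$ at any other point $\beta$. By Lemma~\ref{l:ode}, all derivatives of $f-\tilde f$ vanish at $\beta$. Since $2E<q$, the numerator of $f-\tilde f$ has a zero of order greater than $2E$, and so $\tilde f=f$. Place $f$ first and repeat with the remaining functions.
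\end{proof}

\subsection{Small sets of lines}

A \emph{row} at $\alpha\in[Q]$ is a tuple $\rho=(\rho_0,\dots,\rho_s)$ of polynomials in $\KK[y]$ of degree at most $\Delta$, where $\rho_0$ passes the row test at $\alpha$. A \emph{column} at $\beta\in[Q]$ is a similar tuple $\chi=(\chi_0,\dots,\chi_s)$ in $\KK[x]$, where $\chi_0$ passes the column test at $\beta$. Rows and columns are called \emph{lines}. The kind and the location of a line are part of its data. The \emph{planted} lines are given by $\rho_e=\partial_x^eP^*(\alpha,\cdot)$ and $\chi_f=\partial_y^fP^*(\cdot,\beta)$.

A line has one \emph{patch} at each \emph{position} in $[Q]$. The patch of $\rho$ at position $\beta$ and the patch of $\chi$ at position $\alpha$ are, respectively,
\[
\big(\alpha,\beta,(\rho_e^{(f)}(\beta))_{0\le e,f\le s}\big)\qquad\text{and}\qquad\big(\alpha,\beta,(\chi_f^{(e)}(\alpha))_{0\le e,f\le s}\big).
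\]
A planted row and a planted column have the same patch where they meet. The next lemma is the core of the proof.

\begin{lemma}\label{l:lines}
Let $\cR$ be a set of $w$ non-planted lines, with $1\le w\le2bW$. Then some line of $\cR$ has at most $\kappa$ patches that lie on another line of $\cR$ or on a planted line.
\end{lemma}

\begin{proof}
Call a patch a \emph{crossing} if it lies on both a row and a column of $\cR$. We first show that there are at most $6\Delta\tau w$ crossings. Say that a column $\chi$ at $\beta$ \emph{lies on} $P\in\KK(y)[x]$ if $P$ is regular at $y=\beta$ and $\partial_y^fP(\cdot,\beta)=\chi_f$ for all $f\le s$.

\emph{Step 1: lifting rows.} We delete lines one at a time until no column remains. A crossing is \emph{live} while it lies on a remaining row and a remaining column. If some column has at most $s\Delta$ live crossings, we delete it. Otherwise we delete a row, chosen as follows.

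For a row $\rho$ and $\deg G\le s$, the polynomial $G(\rho)=G(\rho_0,\dots,\rho_s)\in\KK[y]$ has degree at most $s\Delta\le\tau$. By \eqref{e:par}, some nonzero $G\in\KK[Y_0,\dots,Y_s]$ of degree at most $s$ satisfies $G(\rho)=0$ for all remaining rows. Take one of least degree. Its separant satisfies $H(\rho)\ne0$ for some remaining row $\rho$, located at $\alpha$, say. This is the row we delete. With $U_i$ from Lemma~\ref{l:ode}, put
\[
P_\rho(x,y)=\sum_{i=0}^{\Delta}\frac{(x-\alpha)^i}{i!}\,\frac{U_i(\rho)}{H(\rho)^{2i}}\ \in\KK(y)[x].
\]
Over the common denominator $H(\rho)^{2\Delta}$, both numerator and denominator have degree at most $2s\Delta^2=E$ in $y$.

Let $\chi$ be a remaining column, located at $\beta$. Consider the ring $\mathcal A=\KK[y]/(y-\beta)^{s+1}$ and the polynomial
\[
\bar\chi=\sum_{f\le s}\chi_f(x)\,(y-\beta)^f/f!\ \in\mathcal A[x].
\]
If $\chi$ shares a patch with a remaining row $\tilde\rho$ at $\tilde\alpha$, then $\partial_x^e\bar\chi(\tilde\alpha)=\tilde\rho_e$ in $\mathcal A$ for all $e\le s$. So $G[\bar\chi]$, formed with the derivation $\partial_x$, vanishes at $x=\tilde\alpha$. This polynomial has degree at most $s\Delta$ in $x$, and $\chi$ has more than $s\Delta$ live crossings. Hence $G[\bar\chi]=0$.

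Suppose now that $\chi$ shares a patch with $\rho$ and that $H(\rho)(\beta)\ne0$. Then $H[\bar\chi]$ is invertible in $\mathcal A[[x-\alpha]]$. Lemma~\ref{l:ode} gives $\partial_x^i\bar\chi(\alpha)=U_i(\rho)/H(\rho)^{2i}$ in $\mathcal A$ for all $i$. By Taylor's formula, $\chi$ lies on $P_\rho$.

Let $n_\rho$ be the number of $\beta$ such that $H(\rho)(\beta)\neq0$ and some column of $\cR$ at $\beta$ shares a patch with $\rho$ and lies on $P_\rho$. Since $\deg H(\rho)\le s\Delta$, the row $\rho$ has at most $s\Delta+n_\rho$ live crossings when it is deleted. Every crossing ceases to be live at some deletion. So the number of crossings is at most $s\Delta w+\sum_\rho n_\rho$, the sum being over deleted rows.

\emph{Step 2: few rows have the same lift.} Call a deleted row $\rho$, located at $\alpha$, \emph{rich} if $n_\rho>2E$. At each $\beta$ counted in $n_\rho$, we have $\partial_x^eP_\rho(\alpha,\beta)=\rho_e(\beta)$ for all $e\le s$. After clearing the denominator, this is an equation of degree at most $E+\Delta$ in $\beta$. So a rich row satisfies
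\begin{equation}\label{e:rich}
\partial_x^eP_\rho(\alpha,\cdot)=\rho_e,\qquad e\le s.
\end{equation}
Distinct rich rows with the same lift $P$ therefore have distinct locations. Suppose that there were more than $2\Delta$ of them. By Lagrange interpolation in $x$, the function $P$ would be a polynomial of degree at most $\Delta$ in each variable. It would pass more than $2\Delta$ row tests and more than $2E$ column tests. Lemma~\ref{l:code} would give $P=P^*$, and these rows would be planted by \eqref{e:rich}. This is excluded, so each lift comes from at most $2\Delta$ rich rows.

Order the distinct lifts by Lemma~\ref{l:tangent}, with $\LL=\KK(x)$. If a column at $\beta$ lies on several lifts, each of them except the last is tangent at $\beta$ to a later one. A lift carries at most one column at each $\beta$. So there are at most $w+\tau w$ pairs formed by a lift and a column of $\cR$ lying on it. The number of crossings is thus at most
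\[
s\Delta w+2Ew+2\Delta(1+\tau)w\le6\Delta\tau w.
\]

\emph{Step 3: counting shared patches.} Consider a patch lying on $n_1$ rows and $n_2$ columns of $\cR$. If $n_1+n_2\ge2$, then
\[
n_1+n_2\le2(n_1-1)_++2(n_2-1)_++2\cdot\mathbf 1(n_1n_2\ge1).
\]
Two rows at the same location share their patch at $\beta$ exactly when the associated polynomials $\sum_e\rho_e(y)x^e\in\KK(x)[y]$ are tangent at $\beta$. Apply Lemma~\ref{l:tangent} at each location, and do the same for columns. This shows that the sum of $(n_1-1)_++(n_2-1)_+$ over all patches is at most $\tau w$. So there are at most $2\tau w+12\Delta\tau w$ pairs formed by a line and a patch that it shares within $\cR$. Some line thus shares at most $14\Delta\tau$ patches within $\cR$.

This line differs from the planted line of the same kind and location in some component, which has degree at most $\Delta$. So at most $\Delta$ of its patches lie on planted lines. The total is at most $\kappa$.
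\end{proof}

\subsection{Small sets of labels}

A \emph{label} of block $j$ consists of one row and one column at each point of $B_j$. A block has at most $d$ labels. Its \emph{planted} label $S_j$ is the one whose lines are all planted. Labels of different blocks are regarded as distinct.

Let $j\neq c$ be two blocks. A label of either block determines two tables of patches, one indexed by $B_j\times B_c$ and one by $B_c\times B_j$. A label of block $j$ fills the first from its rows and the second from its columns. A label of block $c$ fills the first from its columns and the second from its rows. We call this pair of tables the \emph{$\{j,c\}$-trace} of the label. The labels $S_j$ and $S_c$ have the same $\{j,c\}$-trace.

Let $z$ be a label of block $j$. A \emph{$c$-partner} of $z$ is another label, of block $j$ or $c$, with the same $\{j,c\}$-trace. We say that $z$ is \emph{$c$-matched in} a set $\cF$ if it has a $c$-partner that belongs to $\cF$ or is planted.

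\begin{lemma}\label{l:labels}
Every nonempty set $\cF$ of at most $W$ non-planted labels contains a label that is $c$-matched in $\cF$ for fewer than $2bQ$ blocks $c$.
\end{lemma}

\begin{proof}
The labels of $\cF$ contain at most $2bW$ non-planted lines. By repeated use of Lemma~\ref{l:lines}, we can order them as $\ell_1,\ell_2,\dots$ and find sets $A_i\subset[Q]$ of size at most $\kappa$ such that no patch of $\ell_i$ at a position outside $A_i$ lies on a later line or on a planted line. Give weight $2^{-i}$ to $\ell_i$ and weight $0$ to planted lines. Let $z\in\cF$ have the largest total weight. Then $z$ contains $\ell_1$.

Let $z'$ be a $c$-partner of $z$ that is in $\cF$ or planted. If $z'$ is in block $c$, each patch of $\ell_1$ at a position in $B_c$ lies on a line of $z'$ of the other kind. Hence $B_c\subset A_1$.

If $z'$ is in the same block as $z$, let $\ell_i$ be the first listed line that belongs to exactly one of the two labels. By the choice of $z$, it belongs to $z$. The line of $z'$ with the same kind and location is later or planted, and it has the same patches as $\ell_i$ at all positions in $B_c$. Hence $B_c\subset A_i$.

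In both cases $B_c\subset A_i$ for one of the at most $2b$ lines $\ell_i$ of $z$. Lemma~\ref{l:disp} completes the proof.
\end{proof}

\subsection{Random deletion of labels}

Keep each label independently with probability $d^{-1/k}$.

\begin{lemma}\label{l:thin}
With probability tending to one as $N\to\infty$, the following holds for all $T\subset[k]$ with $|T|\ge m$. Every nonempty set $\cZ$ of at most $p^\gamma$ kept non-planted labels from the blocks of $T$ contains a label, of block $j$ say, that is not $c$-matched in $\cZ$ for some $c\in T\setminus\{j\}$.
\end{lemma}

\begin{proof}
It suffices to treat a fixed $T$. Start with $T'=T$. As long as some point of $[Q]$ belongs to $B_j$ for at least one and at most $2bQ$ indices $j\in T'$, remove these indices from $T'$. Each point causes at most one such step, so at the end $|T'|\ge m-2bQ^2=Q$. The set $A=\bigcup_{j\in T'}B_j$ has more than $\Delta$ points. Each of them belongs to $B_j$ for more than $2bQ$ indices $j\in T'$.

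Call a nonempty set $\cZ$ of non-planted labels \emph{closed} if it has two properties. It lies within the blocks of $T'$ or within a single block. Each of its labels is $c$-matched in $\cZ$ for every $c\in T'$ other than its own block. A set violating the lemma contains a closed set. Indeed, take its labels in the blocks of $T'$ if there are any, and otherwise its labels in any one block that it meets. So it is enough to show that no closed set of size at most $p^\gamma$ is entirely kept.

Let $\cZ$ be closed and let $w=|\cZ|$. Say that a label \emph{uses} a patch if this is the patch of one of its lines at a position in $A$. Let $\omega$ be a patch used by some label of $\cZ$, and let $\cF_\omega\subset\cZ$ be the set of labels that use it. We claim that $|\cF_\omega|>W$.

Take $z\in\cF_\omega$, in block $j$. By symmetry, we may assume that $\omega$ lies on its row at $\alpha$, in position $\beta\in A$. There are at least $2bQ$ blocks $c\in T'\setminus\{j\}$ with $\beta\in B_c$. For each of them, $z$ has a $c$-partner $z'$ that is planted or in $\cZ$. If $z'\in\cZ$ is in block $j$, it uses $\omega$ through its row at $\alpha$. If $z'\in\cZ$ is in block $c$, then $\cZ$ meets two blocks. In that case $j\in T'$, so $\alpha\in A$, and $z'$ uses $\omega$ through its column at $\beta$. Thus every label of $\cF_\omega$ is $c$-matched in $\cF_\omega$ for at least $2bQ$ blocks $c$. The claim follows from Lemma~\ref{l:labels}.

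A label uses at most $2bQ$ patches. So the labels of $\cZ$ use at most $2bQw/W=w/(2k)$ distinct patches in all. A line is determined by its patches at $\Delta+1$ fixed positions in $A$. We can therefore describe $\cZ$ by a list of $\lfloor w/(2k)\rfloor$ matrices in $\KK^{(s+1)\times(s+1)}$ and, for each label, its block and at most $2b(\Delta+1)$ pointers into the list. Since $|\KK|^{(s+1)^2}\le d$, there are at most
\[
d^{\,w/(2k)}\big(k\,w^{2b(\Delta+1)}\big)^w
\]
closed sets of size $w$. Each is entirely kept with probability $d^{-w/k}$. For $w\le p^\gamma$ we have $w^{2b(\Delta+1)}\le p^{1/(4k)}$. The failure probability is thus at most
\[
\sum_{w\ge1}\big(k\,p^{1/(4k)}\,d^{-1/(2k)}\big)^w,
\]
which tends to zero because $p=kd$ and $d\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:parity}}\label{s:prop1}

The procedure draws the grid, enumerates all labels, and keeps each with probability $d^{-1/k}$. The coordinates of a block are its kept labels, padded with dummy coordinates up to a total of $d$. All the planted labels are kept with probability $1/d$. This event is independent of the event of Lemma~\ref{l:thin}, which involves only non-planted labels. So, for large $N$, with probability at least $1/(2d)$ no cell overflows and both events hold. Assume this.

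For (a), attach an independent uniform sign to each pair $\{j,c\}\subset T$ and each value of the $\{j,c\}$-trace that occurs. For a kept label $z$ of a block $j\in T$, let $\xi_z$ be the product, over $c\in T\setminus\{j\}$, of the signs attached to its traces. In the block $j=\min T$, multiply this product by $\sigma$. All other coordinates of $\xi$ are independent uniform signs.

The expectation of $\prod_{z\in Z}\xi_z$ is zero as soon as one of the independent signs occurs exactly once in this product. This is clearly so if $Z$ contains a dummy coordinate or a coordinate outside the blocks of $T$. Otherwise, if $Z\not\subset S$, it follows from Lemma~\ref{l:thin} applied to $Z\setminus S$. If $Z$ is a nonempty proper subset of $\{S_j:j\in T\}$, choose $j,c\in T$ with $S_j\in Z$ and $S_c\notin Z$. The sign of their common trace then occurs once. Finally, if $Z=\{S_j:j\in T\}$, every sign in the product occurs twice, and the product equals $\sigma$.

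For (b), the $k/2\ge Q$ correct labels contain the rows of $P^*$ at more than $\Delta$ locations, and these determine $P^*$. Try each of the $2^k$ subsets of blocks, interpolate, and check the resulting assignment. \qed

\subsection{Proof of Proposition~\ref{p:density}}

The interpolation formula of M.~Riesz \cite[Ch.~X, \S3]{Zyg} states that every trigonometric polynomial $f$ of degree at most $m$ satisfies
\begin{equation}\label{e:riesz}
f'(t)=\sum_{i=1}^{2m}\nu_if(t+t_i),\qquad t_i=\frac{(2i-1)\pi}{2m},\quad\nu_i=\frac{(-1)^{i+1}}{4m\sin^2(t_i/2)},
\end{equation}
and that $\sum_i|\nu_i|=m$. Put $\theta_i=\sin t_i$ and apply \eqref{e:riesz} to $f=\sin^l$ at $t=0$. This gives $\sum_i\nu_i\theta_i^l=\mathbf 1(l=1)$ for $0\le l\le m$.

Let $\eta$ be a rational number in $[\eps/(6m),\eps/(3m)]$, and define
\[
g(x)=1+\eta\sum_{j\le k}\psi(x_j)-\eta\sum_i\nu_i\prod_{j\le k}\big(1+\theta_i\psi(x_j)\big).
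\]
Expanding the products shows that $g$ has the form \eqref{e:g}, with $a_T=-\eta\sum_i\nu_i\theta_i^{|T|}$. Since $2^k\le1/\eps$, we have $\sum_T|a_T|\le2^k\eta m\le1/3$.

Let $\lambda=\eta/(2\sqrt b)$ and $g^*(x)=\exp(\lambda\sum_jx_j-k\lambda^2/2)$. All norms below are taken under $\cN_k(0,I)$. Each product in $g$ is a probability density, so the last term of $g$ has $L_1$ norm at most $\eta m$. Next,
\[
\Big\|\lambda\sum_jx_j-\eta\sum_j\psi(x_j)\Big\|_{L_1}\le\lambda ke^{-2b}\le\eta,
\]
and
\[
\Big\|g^*-1-\lambda\sum_jx_j\Big\|_{L_2}=\big(e^{k\lambda^2}-1-k\lambda^2\big)^{1/2}\le k\lambda^2\le\eta.
\]
Hence $\|g-g^*\|_{L_1}\le\eta(m+2)\le\eps$, and the total variation distance is at most $\eps/2$. \qed

\subsection{Proof of Theorem~\ref{t:cov}}

Applying \eqref{e:riesz} twice to $\sin^l$ gives nodes $\theta_i'\in[-1,1]$ and weights $\nu_i'$ such that $\sum_i|\nu_i'|\le m^2/2$ and $\sum_i\nu'_i(\theta'_i)^l=\mathbf 1(l=2)$ for $0\le l\le m$. Take a rational $\eta\in[\eps/(6m^2),\eps/(3m^2)]$ and put
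\[
g(x)=1+\eta\sum_{j<c}\psi(x_j)\psi(x_c)-\eta\sum_i\nu_i'\prod_{j\le k}\big(1+\theta'_i\psi(x_j)\big).
\]
Again $g$ has the form \eqref{e:g}, with $\sum_T|a_T|\le1/3$.

Let $\lambda=\eta/(4b)$. Let $M$ be the $k\times k$ matrix with zero diagonal and all other entries equal to $\lambda$, and let $g^*$ be the density of $\cN_k(0,I+M)$ with respect to $\cN_k(0,I)$. The projection of $g^*$ on polynomials of degree at most $2$ is $1+\lambda\sum_{j<c}x_jx_c$. The remainder has squared $L_2$ norm
\[
\det(I-M^2)^{-1/2}-1-\tfrac12\|M\|_{\rm F}^2\le\|M\|_{\rm F}^4\le\eta^2 .
\]
Replacing each $\lambda x_jx_c$ by $\eta\psi(x_j)\psi(x_c)$ costs at most $\lambda k^2e^{-2b}\le\eta$ in $L_1$. So $\|g-g^*\|_{L_1}\le\eta(m^2/2+2)\le\eps$.

Repeat the proof of Theorem~\ref{t:main} with this pair $(g,g^*)$. The inliers are now $D$-wise Gaussian with mean $0$ and covariance $\Sigma$, where $\Sigma-I$ equals $M$ on $S\times S$ and vanishes elsewhere. With $v=\mathbf 1_S/\sqrt k$, we have $\Sigma-I\preceq\lambda k\,vv^\top$ and $v^\top(\Sigma-I)v=\lambda(k-1)$.

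We may take $\hat\Sigma$ symmetric. If $\|\hat\Sigma-\Sigma\|_\op\le\lambda k/100$, a leading unit eigenvector $\hat v$ of $\hat\Sigma$ satisfies $(\hat v^\top v)^2\ge0.97$. So one of $\pm\hat v$ is within $1/2$ of $v$, with room for numerical error, and the decoding step applies to it. Finally, $\lambda k/100\ge\eps k/(CK^{12}b^{63})$, which exceeds the stated threshold for small $\eps$. \qed

\subsection{Proofs of Facts~\ref{f:minimax} and~\ref{f:IR}}\label{s:upper}

Let $r=\lceil\log(1/\eps)\rceil$ and $\zeta_i=Y_i-\mu$. Since $4\le2r\le D$, the moments of $\zeta_i$ of degree at most $2r$ are standard Gaussian. Below, $u$ ranges over unit vectors.

\begin{proof}[Proof of Fact~\ref{f:minimax}]
Let $\Phi$ be the standard normal distribution function and let $\Psi(t)=\Phi(t/2)-1/2$. Fourier inversion gives $\|\Psi^{(2r)}\|_\infty\le4^{-r}(2r-2)!!$. Since $\Psi$ is odd, Taylor's formula yields
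\[
|\bE\Psi(u^\top\zeta_1)|\le4^{-r}\,\frac{(2r-2)!!\,(2r-1)!!}{(2r)!}\le\eps .
\]
Let $\hat\mu$ minimize $J_n(\theta)=\sup_un^{-1}\sum_i\Psi(u^\top(X_i-\theta))$, and put $J(\theta)=\sup_u\bE\Psi(u^\top(Y_1-\theta))$. Then $J(\mu)\le\eps$. Taking $u$ in the direction of $\mu-\theta$ and using $\bP(|u^\top\zeta_1|\le2)\ge3/4$, we get
\[
J(\theta)\ge C^{-1}(\|\theta-\mu\|\wedge1)-\eps.
\]
The function $\Psi+1/2$ is a mixture of indicators of half-lines. So the Vapnik--Chervonenkis inequality gives $\bE\sup_\theta|J_n(\theta)-J(\theta)|\le\eps+C\sqrt{p/n}$. The claim follows from $J_n(\hat\mu)\le J_n(\mu)$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{f:IR}]
Let $M_1=\sup_w\|\sum_iw_i\zeta_i\|$ and $M_2=\sup_w\|\sum_iw_i\zeta_i\zeta_i^\top-I\|_\op$, where $w$ ranges over probability vectors with entries at most $1/(n(1-2\eps))$. Proposition~1 and Lemma~2 of \cite{DM}, with the recursion in Section~3 of that paper, give
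\begin{equation}\label{e:DM}
\bE\|\hat\mu^{\rm IR}-\mu\|\le C\big(\eps+\bE M_1+\sqrt{\eps\,\bE M_2}\big).
\end{equation}
These steps use only that the $\zeta_i$ are centered with identity covariance.

Write $(1-2\eps)w_i=1/n-w_i'$, so that $0\le w'_i\le1/n$ and $\sum_iw_i'=2\eps$. Let $t=2er$ and put
\[
M_3=\Big\|\frac1n\sum_i\zeta_i\zeta_i^\top-I\Big\|_\op,\qquad M_4=2\eps t+\sup_u\frac1n\sum_i\big((u^\top\zeta_i)^2-t\big)_+ .
\]
Then $\sum_iw_i'(u^\top\zeta_i)^2\le M_4$ for all $u$. With the Cauchy--Schwarz inequality, this gives
\[
M_1\le C\Big(\Big\|\frac1n\sum_i\zeta_i\Big\|+\sqrt{\eps M_4}\Big),\qquad M_2\le C(M_3+M_4).
\]
Bounding the operator norm by the Frobenius norm gives $\bE M_3\le Cp/\sqrt n\le C\eps$. We also have $\bE((u^\top\zeta_1)^2-t)_+\le t(2r/t)^r\le t\eps$. Finally,
\[
(a^2-t)_+=a^2-\int_0^t\mathbf 1(a^2>y)\,dy .
\]
So, by the Vapnik--Chervonenkis inequality, the average in $M_4$ deviates from its mean, uniformly in $u$, by at most $\bE M_3+Ct\sqrt{p/n}$ in expectation. Hence $\bE M_4\le C\eps\log(1/\eps)$, and \eqref{e:DM} gives the claim.
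\end{proof}

\end{document}
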